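\documentclass[12pt,oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{babel}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}

\title{On Voiculescu's Problem on Continuity of Free Fisher Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer in the negative the continuity problem and the change of variables
problem for non-microstates free entropy. There is a pair of self-adjoint
variables for which the function
\[
t\mapsto\Phi^{*}(X_{1}+\sqrt{t}S_{1},X_{2}+\sqrt{t}S_{2})
\]
has a jump at some $t>0$. There is also a pair of finite free Fisher
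information for which $\chi^{*}(X_{1}+X_{2},X_{2})\neq\chi^{*}(X_{1},X_{2})$.
\end{abstract}
\maketitle

\section{Introduction.}

Let $X=(X_{1},\ldots,X_{n})$ be self-adjoint elements of a tracial von Neumann
algebra, and let $S=(S_{1},\ldots,S_{n})$ be a standard semicircular family
free from $X$. In \cite{Voi98} Voiculescu introduced the free Fisher
information $\Phi^{*}(X)$ and defined the non-microstates free entropy by
\begin{equation}
\chi^{*}(X)=\frac{1}{2}\int_{0}^{\infty}\left(\frac{n}{1+t}
-\Phi^{*}(X+\sqrt{t}S)\right)dt+\frac{n}{2}\log2\pi e.\label{eq:chi}
\end{equation}
He showed that $t\mapsto\Phi^{*}(X+\sqrt{t}S)$ is decreasing, right continuous
and bounded by $n/t$. Two problems go back to that paper (see also the survey
\cite{Voi02}). The first is whether this function is continuous. The second is
whether $\chi^{*}$ obeys the change of variables formula which holds for the
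microstates free entropy $\chi$ \cite{Voi94}. For a linear map
$A\in GL_{n}(\mathbb{R})$ the formula would read
\begin{equation}
\chi^{*}(AX)=\chi^{*}(X)+\log|\det A|.\label{eq:cov}
\end{equation}

For $n=1$ both answers are positive, and there are explicit formulas for the
quantities involved \cite{Voi98,Bia97}. For any $n$, (\ref{eq:cov}) follows
from the definition if $A$ is a multiple of an orthogonal matrix. Further cases
come from comparing the two entropies: one always has $\chi\leq\chi^{*}$
\cite{BCG03}, with equality for a class of free Gibbs laws with convex
potentials \cite{Jek20}. Counterexamples to the equality $\chi=\chi^{*}$ have
recently been found; see \cite{Jek26} and the references there. The inequality
of the two entropies does not in itself decide either problem, and to our
knowledge both have remained open.

We show that both answers are negative for every $n\geq2$. The jump of
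$\Phi^{*}$ can be almost as large as the elementary bounds permit
(Theorem \ref{thm:jump}), and a jump occurs already for two variables
(Theorem \ref{thm:pair}). For pairs, (\ref{eq:cov}) is valid only for the
multiples of orthogonal matrices (Theorem \ref{thm:cov} and Corollary
\ref{cor:cov}). In particular, one can have
\[
\chi^{*}(X_{1}+X_{2},X_{2})\neq\chi^{*}(X_{1},X_{2}).
\]

As in Shlyakhtenko's proof \cite{Shl07} of the
free version of the monotonicity theorem of \cite{ABBN04}, we write the
conjugate variable of a sum as the conditional expectation of an explicit
vector. In our setting this turns $\Phi^{*}$ into the
error made in estimating $X$ from $X+\sqrt{t}S$. We take for $X$ a long list of
elements of the factor of a group with property (T). Projecting a suitable Wick
series shows that the error is nearly maximal while $t$ is still small. On the
other hand, property (T) forces the error, for small $t$, to be either nearly
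zero or nearly maximal. It therefore has to jump.

Several ingredients are adapted from other work. The link between Fisher
information and estimation error is classical \cite{GSV05}. Lemma
\ref{lem:large} is a free counterpart of the cumulant bound of Schramm and Wein
\cite{SW22}, and cumulants were used to describe conjugate variables in
\cite{NSS02}. We have not compared our construction in detail with those
discussed in \cite{Jek26}, and this lemma may have a counterpart there. The use
of central vectors in the basic construction is due to Christensen and Popa
\cite{Chr79,Pop06}. The proof of Lemma \ref{lem:noise} is the deformation
argument of Ioana, Peterson and Popa \cite{IPP08}. The main new step is the
dichotomy of Lemma \ref{lem:gap}.

The jump is constructed in Section \ref{sec:jump}. In Section \ref{sec:two} we
pass to two variables and treat the change of variables formula.

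\section{Discontinuity of Free Fisher Information.\label{sec:jump}}

Denote by $\partial_{i}$ the free difference quotients. The conjugate variables
of a self-adjoint tuple $Y$ are the vectors $J_{i}\in L^{2}(W^{*}(Y))$ such that
\[
\tau(J_{i}P(Y))=\tau\otimes\tau(\partial_{i}P(Y))
\]
for all non-commutative polynomials $P$. If they exist, then
$\Phi^{*}(Y)=\sum\|J_{i}\|_{2}^{2}$; otherwise $\Phi^{*}(Y)=\infty$. We shall
use Dabrowski's theorem \cite{Dab10} that $W^{*}(Y)$ is a factor if $Y$ has at
least two entries and $\Phi^{*}(Y)<\infty$. We write $E_{N}$ for the
trace-preserving conditional expectation onto $N$, and $\|\cdot\|$ for the
operator norm.

We also need the following standard properties of a tracial free product
$A_{1}*A_{2}$, which can be read off from its decomposition into reduced words.
\begin{itemize}
\item[(F1)] If $B\subset A_{1}$, then $E_{B\vee A_{2}}$ agrees with $E_{B}$ on
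$A_{1}$.
\item[(F2)] As an $A_{1}$-$A_{2}$ bimodule, $L^{2}(A_{1}*A_{2})$ is a multiple
of $L^{2}(A_{1})\otimes L^{2}(A_{2})$.
\item[(F3)] The $A_{1}$-bimodule $L^{2}(A_{1}*A_{2})\ominus L^{2}(A_{1})$ is a
multiple of $L^{2}(A_{1})\otimes L^{2}(A_{1})$. Hence if $p\in M_{k}(A_{1})$ is
a projection, an element of $pM_{k}(A_{1}*A_{2})p$ which commutes with a diffuse
subalgebra of $pM_{k}(A_{1})p$ belongs to $M_{k}(A_{1})$.
\end{itemize}

The identities in our first lemma are due to Voiculescu.

\begin{lem}\label{lem:cond}
Let $Y_{i}=X_{i}+\sqrt{t_{i}}S_{i}$, where $t_{i}>0$ and $S$ is free from $X$.
Put $E=E_{W^{*}(Y)}$. Then the conjugate variables of $Y$ are
$J_{i}=t_{i}^{-1/2}E(S_{i})$, and
\[
\|J_{i}\|_{2}^{2}=\frac{1}{t_{i}}-\frac{\|X_{i}-EX_{i}\|_{2}^{2}}{t_{i}^{2}},
\qquad\sum_{i}[J_{i},Y_{i}]=0.
\]
\end{lem}

\begin{proof}
The semicircular integration by parts formula gives
$\tau(S_{i}P(Y))=\sqrt{t_{i}}\,\tau\otimes\tau(\partial_{i}P(Y))$, which
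identifies $J_{i}$. Its norm is found from
$X_{i}-EX_{i}=-\sqrt{t_{i}}(S_{i}-ES_{i})$. Finally, for $P=P(Y)$,
\begin{align*}
\sum_{i}\tau([J_{i},Y_{i}]P)
&=\sum_{i}\tau\otimes\tau\big(\partial_{i}(Y_{i}P-PY_{i})\big)\\
&=\sum_{i}\tau\otimes\tau\big(\partial_{i}P\,(Y_{i}\otimes1)
-(1\otimes Y_{i})\,\partial_{i}P\big),
\end{align*}
because $\tau$ is a trace. The last sum telescopes to
$\tau\otimes\tau(P\otimes1-1\otimes P)=0$.
\end{proof}

Fix an ICC group $\Gamma$ with property (T), for instance $SL_{3}(\mathbb{Z})$.
Let $M=L(\Gamma)$, with canonical unitaries $u_{g}$. Given a self-adjoint tuple
$X$ in $M$ and a Hilbert $M$-bimodule, put
\[
T\eta=\sum_{i}X_{i}\eta X_{i},
\]
and let $\Pi$ be the projection onto the $M$-central vectors. For $0<\rho<1$, we
call $X$ \emph{$\rho$-expanding} if $\sum X_{i}^{2}=1$ and $\|T-\Pi\|\leq\rho$
on every Hilbert $M$-bimodule. In this case $T\Pi=\Pi T=\Pi$.

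Such tuples exist for every $\rho$. Let $\mu_{0}$ be a symmetric probability
measure whose support is a finite generating set of $\Gamma$, and which gives
mass at least $1/2$ to the identity. By property (T) \cite{BHV08}, there is
$\rho_{0}<1$ such that in every unitary representation the average over
$\mu_{0}$ is within $\rho_{0}$ of the projection onto the invariant vectors.
Choose $k$ with $\rho_{0}^{k}\leq\rho$, put $\mu=\mu_{0}^{*k}$, and let $X$
consist of the elements
\[
\sqrt{\mu(g)}\,\frac{u_{g}+u_{g}^{*}}{2},\qquad
\sqrt{\mu(g)}\,\frac{u_{g}-u_{g}^{*}}{2i},\qquad g\in\operatorname{supp}\mu.
\]
Then $\sum X_{i}^{2}=1$ and $T\eta=\sum_{g}\mu(g)u_{g}\eta u_{g}^{*}$, so $X$ is
$\rho$-expanding. Appending zeros to a tuple does not affect this property.

From now on $\cM=M*W^{*}(\cS)$, where $\cS$ is a finite standard semicircular
family containing $S_{1},\ldots,S_{n}$. For a von Neumann subalgebra
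$N\subset\cM$ we put
\[
m(X|N)=\sum_{i}\|X_{i}-E_{N}X_{i}\|_{2}^{2}.
\]
If $\sum X_{i}^{2}=1$, this equals $1-\sum\|E_{N}X_{i}\|_{2}^{2}$ and lies in
$[0,1]$.

\begin{lem}\label{lem:large}
If $X$ is $\rho$-expanding and $t\geq512\rho$, then
\[
m(X|W^{*}(X+\sqrt{t}S))\geq1-2\rho.
\]
\end{lem}

\begin{proof}
Let $Y=X+\sqrt{t}S$ and $E=E_{W^{*}(Y)}$. We shall find vectors $\eta_{i}$ of
small norm with $E\eta_{i}=EX_{i}$.

The bimodule $L^{2}(M)\otimes L^{2}(M)$ has no non-zero central vectors. Thus,
summing over the words $\bi=(i_{1},\ldots,i_{r})$ of length $r\geq1$,
\begin{equation}
\sum_{\bi}|\tau(X_{i_{1}}\cdots X_{i_{r}})|^{2}
=\langle T^{r}(1\otimes1),1\otimes1\rangle\leq\rho^{r}.\label{eq:moments}
\end{equation}
The free cumulant $\kappa_{r}(X_{i_{1}},\ldots,X_{i_{r}})$ is a sum over at most
$4^{r-1}$ non-crossing partitions. Each term is a product of moments over the
blocks, multiplied by a value of the M\"obius function, whose modulus is at most
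$4^{r-1}$ \cite{NS06}. As a function of $\bi$, each product of moments has
$\ell^{2}$ norm at most $\rho^{r/2}$, by (\ref{eq:moments}). Therefore
\begin{equation}
\sum_{\bi}|\kappa_{r}(X_{i_{1}},\ldots,X_{i_{r}})|^{2}\leq256^{r-1}\rho^{r}.
\label{eq:cumulants}
\end{equation}

Identify $L^{2}(W^{*}(S))$ with the full Fock space over $\mathbb{C}^{n}$, and
let $W_{\bi}$ be the Wick polynomials which correspond to its standard
orthonormal basis. Expansion into creation and annihilation operators shows that
$\tau(W_{\bi}^{*}S_{j_{1}}\cdots S_{j_{r}})$ counts the non-crossing partitions
of $\{0,\ldots,r\}$ of the following kind: the non-zero elements of the block of
$0$ carry the word $\bi$, and every other block is a pair carrying equal
letters. The moment-cumulant relations determine the cumulants, and so
\[
\kappa_{r+1}(W_{\bi}^{*},S_{j_{1}},\ldots,S_{j_{r}})=\delta_{\bi\bj}.
\]
Define
\[
\eta_{i}=\sum_{r\geq0}t^{-r/2}\sum_{|\bj|=r}
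\kappa_{r+1}(X_{i},X_{j_{1}},\ldots,X_{j_{r}})W_{\bj}^{*}.
\]
By (\ref{eq:cumulants}),
$\sum_{i}\|\eta_{i}\|_{2}^{2}\leq\rho\sum_{r\geq0}(256\rho/t)^{r}\leq2\rho$.

Cumulants are $L^{2}$-continuous in their first argument, and mixed cumulants of
$M$ and $W^{*}(S)$ vanish. Hence, for all $r\geq0$,
\begin{align*}
\kappa_{r+1}(\eta_{i},Y_{j_{1}},\ldots,Y_{j_{r}})
&=t^{r/2}\kappa_{r+1}(\eta_{i},S_{j_{1}},\ldots,S_{j_{r}})\\
&=\kappa_{r+1}(X_{i},X_{j_{1}},\ldots,X_{j_{r}})\\
&=\kappa_{r+1}(X_{i},Y_{j_{1}},\ldots,Y_{j_{r}}).
\end{align*}
The moment-cumulant formula now gives $\tau(\eta_{i}P(Y))=\tau(X_{i}P(Y))$ for
every polynomial $P$. Thus $E\eta_{i}=EX_{i}$, and
$\sum\|EX_{i}\|_{2}^{2}\leq2\rho$.
\end{proof}

We next compare $m(X|N)$ with a number which does not depend on $X$. Let
$e=e_{N}$ be the Jones projection, and let $\cA=\langle\cM,e\rangle$ be the basic
construction, with its trace $\Tr(xey)=\tau(xy)$ (see \cite[Appendix F]{BO08}).
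We regard $L^{2}(\cA)$ as an $M$-bimodule and set
\[
h=\Pi e,\qquad\delta(N)=\|e-h\|_{2}^{2}=1-\Tr(h^{2}).
\]

\begin{lem}\label{lem:compare}
We have $h\in M'\cap\cA$, $0\leq h\leq1$ and $\Tr(h)\leq1$. For every
$\rho$-expanding tuple $X$,
\[
(1-\rho)\delta(N)\leq m(X|N)\leq(1+\rho)\delta(N).
\]
\end{lem}

\begin{proof}
On $\cA$ the map $T$ is unital, positive and trace-preserving, and $T^{r}e\to h$
in $L^{2}(\cA)$. This gives the first assertions. Since
$\Tr(X_{i}eX_{i}e)=\|E_{N}X_{i}\|_{2}^{2}$, we have
\[
m(X|N)=\langle(1-T)e,e\rangle=\langle(1-T)(e-h),e-h\rangle.
\]
It remains to note that $\|T\|\leq\rho$ on the range of $1-\Pi$.
\end{proof}

The following lemma says that no copy of $M$ is strongly correlated with the
noise. It is important that the bound does not depend on $n$.

\begin{lem}\label{lem:noise}
Let $X$ be a self-adjoint tuple in $M$ with $\sum X_{i}^{2}=1$. Let
$p\in M_{k}(\cM)$ be a non-zero projection and let $\phi:M\to pM_{k}(\cM)p$ be a
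normal unital $*$-homomorphism. Then the operator
\[
K\eta=\sum_{i}S_{i}\,\eta\,\phi(X_{i})
\]
on $H=M_{1\times k}(L^{2}(\cM))p$ has norm at most $2$.
\end{lem}

\begin{proof}
It is enough to find a non-zero projection $q\in\phi(M)'\cap pM_{k}(\cM)p$ such
that $\|K\|\leq2$ on $Hq$. Indeed, such subspaces reduce $K$. We may then take a
maximal orthogonal family of these projections, and apply the same statement to
the restriction of $\phi$ to the complement of their sum.

Let $\widetilde{\cM}=\cM*W^{*}(\cS')$, where $\cS'=\{s':s\in\cS\}$ is a second
standard semicircular family. Let $\alpha_{\theta}$ be the automorphism which
fixes $M$ and rotates each pair $(s,s')$ through the angle $\theta$. Let $\beta$
fix $\cM$ and send each $s'$ to $-s'$. Then
$\beta\alpha_{\theta}=\alpha_{-\theta}\beta$. We apply these maps entrywise to
matrices. Call $\theta$ \emph{good} if there is a non-zero partial isometry
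$v\in\alpha_{\theta}(p)M_{k}(\widetilde{\cM})p$ such that
\begin{equation}
v\phi(x)=\alpha_{\theta}(\phi(x))v,\qquad x\in M.\label{eq:intertwine}
\end{equation}

All sufficiently small $\theta$ are good. To see this, consider the
representation $\eta\mapsto\alpha_{\theta}(\phi(u_{g}))\eta\phi(u_{g})^{*}$ of
$\Gamma$ on $\alpha_{\theta}(p)M_{k}(L^{2}(\widetilde{\cM}))p$. As $\theta\to0$,
the vector $\alpha_{\theta}(p)p$ becomes almost invariant and its norm tends to
$\|p\|_{2}$. By property (T) there is a non-zero invariant vector, and its polar
part satisfies (\ref{eq:intertwine}).

If $\theta$ is good, then so is $2\theta$. Indeed, $v^{*}v$ commutes with the
diffuse algebra $\phi(M)$, so it belongs to $M_{k}(\cM)$ by (F3) and is fixed by
$\beta$. Hence $v\beta(v)^{*}$ is a non-zero partial isometry, and
\[
v\beta(v)^{*}\alpha_{-\theta}(\phi(x))=v\phi(x)\beta(v)^{*}
=\alpha_{\theta}(\phi(x))v\beta(v)^{*}.
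\]
Its image under $\alpha_{\theta}$ satisfies (\ref{eq:intertwine}) for the angle
$2\theta$.

It follows that $\pi/2$ is good. Take the corresponding $v$, and put $q=v^{*}v$
and $\phi'=\alpha_{\pi/2}\circ\phi$. As above, $q\in\phi(M)'\cap pM_{k}(\cM)p$.
The map $\eta\mapsto\eta v^{*}$ embeds $Hq$ isometrically into
$M_{1\times k}(L^{2}(\widetilde{\cM}))$ and intertwines $K$ with
$K'\eta=\sum S_{i}\eta\phi'(X_{i})$. The entries of $\phi'(X_{i})$ lie in
$M*W^{*}(\cS')$, which is free from $W^{*}(\cS)$. By (F2) we may therefore write
$K'=\sum S_{i}\otimes R_{i}$, where the $S_{i}$ act on the Fock space
$L^{2}(W^{*}(\cS))$, and the $R_{i}$ are self-adjoint with $\sum R_{i}^{2}\leq1$.
On the Fock space $S_{i}=\ell_{i}+\ell_{i}^{*}$, with
$\ell_{i}^{*}\ell_{j}=\delta_{ij}$. Hence
\[
\|K'\|\leq2\Big\|\sum\ell_{i}\otimes R_{i}\Big\|
=2\Big\|\sum R_{i}^{2}\Big\|^{1/2}\leq2.\qedhere
\]
\end{proof}

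\begin{lem}\label{lem:gap}
Let $X$ be $\rho$-expanding, $t>0$ and $\varepsilon\geq0$. Let $N\subset\cM$ be
a subfactor which contains self-adjoint elements $Y_{i}$ with
$\sum\|Y_{i}-X_{i}-\sqrt{t}S_{i}\|\leq\varepsilon$. Put
\[
\gamma=\left(\frac{2\sqrt{t}+\varepsilon}{1-\rho}\right)^{2}.
\]
Then either $\delta(N)\leq4\gamma$ or $\delta(N)\geq1-2\gamma$.
\end{lem}

\begin{proof}
We may assume that $\gamma<1/4$. We first show that every non-zero projection
$f\in M'\cap\cA$ of finite trace satisfies
\begin{equation}
\Tr(f)\geq1\qquad\text{and}\qquad\Tr((h-h^{2})f)\leq\gamma\Tr(f).\label{eq:f}
\end{equation}

Since $\cA$ is a factor and $\Tr(e)=1$, there is a finite row
$v=(v_{1},\ldots,v_{k})$ with entries in $\cA e$ such that $vv^{*}=f$. Recall
that $e\cA e=Ne$. Thus $v^{*}v=pe$ for a projection $p\in M_{k}(N)$, and
$v^{*}xv=\phi(x)e$ defines a normal unital $*$-homomorphism
$\phi:M\to pM_{k}(N)p$. Identify $L^{2}(\cA)e$ with $L^{2}(\cM)$ by
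$ye\leftrightarrow y$. Then $\eta\mapsto\eta v$ is a unitary
\begin{equation}
L^{2}(\cA)f\longrightarrow M_{1\times k}(L^{2}(\cM))p.\label{eq:unitary}
\end{equation}
It commutes with the left action of $\cM$, and carries right multiplication by
$x\in M$ to right multiplication by $\phi(x)$.

The image $w$ of $f$ under (\ref{eq:unitary}) satisfies $xw=w\phi(x)$, so that
$ww^{*}$ commutes with $M$. By (F3), $M'\cap\cM=\mathbb{C}$, and hence $ww^{*}$
is a scalar $c>0$. Then $c^{-1}w^{*}w$ is a subprojection of $p$ on which
$\Tr_{k}\otimes\tau$ takes the value $1$. Here $\Tr_{k}$ is the unnormalized
matrix trace. Since $\Tr(f)=(\Tr_{k}\otimes\tau)(p)$, the first part of
(\ref{eq:f}) follows.

For the second part, define $T_{Y}\eta=\sum Y_{i}\eta X_{i}$ on $L^{2}(\cA)f$.
By (\ref{eq:unitary}) and Lemma \ref{lem:noise}, and since $\|X_{i}\|\leq1$,
\[
\|T_{Y}-T\|\leq2\sqrt{t}+\varepsilon.
\]
Let $L$ be left multiplication by $e$. It commutes with $T_{Y}$, because
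$Y_{i}\in N$. Also $Tf=f$. Consequently
\[
(1-T)(ef)=[L,T]f=[L,T-T_{Y}]f.
\]
Since $2L-1$ is unitary, $\|[L,R]\|\leq\|R\|$ for every operator $R$. We obtain
\[
(1-\rho)\|(1-\Pi)(ef)\|_{2}\leq\|(1-T)(ef)\|_{2}
\leq(2\sqrt{t}+\varepsilon)\|f\|_{2}.
\]
As $f$ commutes with $M$, we have $\Pi(ef)=hf$ and $\Tr(ef)=\Tr(hf)$. Thus
$\|(1-\Pi)(ef)\|_{2}^{2}=\Tr((h-h^{2})f)$, and (\ref{eq:f}) is proved.

The spectral projections of $h$ for sets bounded away from $0$ belong to
$M'\cap\cA$ and have finite trace. By the second part of (\ref{eq:f}), the
spectral projection for $\{x:x-x^{2}>\gamma\}$ must vanish. So the spectrum of
$h$ lies in $[0,2\gamma]\cup[1-2\gamma,1]$. If $h\leq2\gamma$, then
$\Tr(h^{2})\leq2\gamma\Tr(h)\leq2\gamma$, that is, $\delta(N)\geq1-2\gamma$.
Otherwise the spectral projection for $[1-2\gamma,1]$ is non-zero, and so has
trace at least $1$. In this case $\Tr(h^{2})\geq(1-2\gamma)^{2}$ and
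$\delta(N)\leq4\gamma$.
\end{proof}

If $\sum X_{i}^{2}=1$, Lemma \ref{lem:cond} confines $\Phi^{*}(X+\sqrt{t}S)$ to
the interval $[n/t-1/t^{2},n/t]$. It can cross almost all of this interval in a
single jump:

\begin{thm}\label{thm:jump}
For every $\varepsilon>0$ there are a self-adjoint tuple $X$ with
$\sum X_{i}^{2}=1$ and a number $t_{0}>0$ such that
\[
\lim_{t\uparrow t_{0}}\Phi^{*}(X+\sqrt{t}S)-\Phi^{*}(X+\sqrt{t_{0}}S)
\geq\frac{1-\varepsilon}{t_{0}^{2}}.
\]
\end{thm}

\begin{proof}
Let $\rho=10^{-6}\min(\varepsilon,1)$, and let $X$ be a $\rho$-expanding
$n$-tuple with $n\geq2$. Put $N_{t}=W^{*}(X+\sqrt{t}S)$ and $m(t)=m(X|N_{t})$.
By Lemma \ref{lem:cond},
\[
\Phi^{*}(X+\sqrt{t}S)=\frac{n}{t}-\frac{m(t)}{t^{2}}.
\]
In particular $N_{t}$ is a factor, $m(t)\leq nt$, and $m$ is right continuous.
For $0<t\leq512\rho$, Lemmas \ref{lem:compare} and \ref{lem:gap} give
\begin{equation}
m(t)\leq17t\qquad\text{or}\qquad m(t)\geq1-\rho-9t.\label{eq:alternative}
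\end{equation}
Let $t_{0}=\inf\{t>0:m(t)\geq1/2\}$. Then $t_{0}\geq1/(2n)$, and
$t_{0}\leq512\rho$ by Lemma \ref{lem:large}. The first alternative in
(\ref{eq:alternative}) holds for $t<t_{0}$. By right continuity the second holds
at $t_{0}$. So $m$ jumps at $t_{0}$ by at least
$1-\rho-26t_{0}\geq1-\varepsilon$.
\end{proof}

\section{The Case of Two Variables.\label{sec:two}}

We now encode two $n$-tuples $X$ and $X'$ of self-adjoint contractions in $M$,
where $n\geq2$, as a pair of matrices. Let $e_{ij}$ be the matrix units, and put
\[
B=\sum_{j=2}^{n}(e_{1j}+e_{j1}),\qquad D=\diag(1,2,\ldots,n).
\]
For a large parameter $\Lambda$, define elements of $M_{n}(M)$ by
\[
Z=\diag(X_{1},\ldots,X_{n})+\Lambda B,\qquad
Z'=\diag(X_{1}',\ldots,X_{n}')+\Lambda^{2}D.
\]

Take $\cS$ to have $2n^{2}$ elements. Using each of them once, form self-adjoint
matrices $G,G'\in M_{n}(\cM)$ whose diagonal entries are $S_{j}$ and $S_{j}'$
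respectively, and whose entries above the diagonal have the form
$(s_{1}+is_{2})/\sqrt{2}$. Then $G/\sqrt{n}$ and $G'/\sqrt{n}$ form a standard
semicircular family free from $M_{n}(M)$. This is the usual matrix model
\cite[Chapter 5]{VDN92}: the two matrices are semicircular over $M_{n}(M)$, with
scalar covariance. For $a,b>0$ let
\[
Y=Y_{a}=Z+\sqrt{a}\,G,\qquad Y'=Y_{b}'=Z'+\sqrt{b}\,G',
\]
and let $J,J'$ be the conjugate variables of the pair $(Y,Y')$.

\begin{lem}\label{lem:matrix}
Let $(a,b)$ range over a compact subset of $(0,\infty)^{2}$. For all large
$\Lambda$ there are subfactors $N=N_{a,b}\subset\cM$ with the following
properties, in which the implied constants do not depend on $a$, $b$ or
$\Lambda$.
\begin{itemize}
\item[(i)] Each of $X_{j}+\sqrt{a}S_{j}$ and $X_{j}'+\sqrt{b}S_{j}'$ is within
$O(1/\Lambda)$, in operator norm, of a self-adjoint element of $N$.
\item[(ii)] $m(X|N)\geq m(X|Q)-O(1/\Lambda)$, where
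$Q=W^{*}(X+\sqrt{a}S,X'+\sqrt{b}S')$.
\item[(iii)] We have
\begin{align*}
n^{3}\|J\|_{2}^{2}&=\frac{n^{2}-n+1}{a}-\frac{m(X|N)}{a^{2}}+O(1/\Lambda),\\
n^{3}\|J'\|_{2}^{2}&=\frac{n}{b}-\frac{m(X'|N)}{b^{2}}+O(1/\Lambda).
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
Write $x\approx y$ if $\|x-y\|=O(1/\Lambda)$. Let $\cN=W^{*}(Y,Y')$ and
$E=E_{\cN}$. Since $Y'=\Lambda^{2}D+O(1)$, the spectrum of $Y'$ splits into $n$
parts, near the points $j\Lambda^{2}$. By the Riesz formula, the corresponding
projections $p_{j}\in\cN$ satisfy $\|p_{j}-e_{jj}\|=O(\Lambda^{-2})$. As
$\|Y\|=O(\Lambda)$, it follows that
\begin{equation}
p_{i}Yp_{j}\approx e_{ii}Ye_{jj}.\label{eq:blocks}
\end{equation}

For $j\geq2$ put $y_{j}=p_{1}Yp_{j}$, so that $y_{j}/\Lambda\approx e_{1j}$. The
polar part $f_{j}\in\cN$ of $y_{j}$ then satisfies $f_{j}^{*}f_{j}=p_{j}$,
$f_{j}f_{j}^{*}=p_{1}$ and $f_{j}\approx e_{1j}$. Put $f_{1}=p_{1}$, and let
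$u_{0}$ be the polar part of $e_{11}p_{1}$. Then
$u=\sum_{j}e_{j1}u_{0}f_{j}$ is a unitary with $u\approx1$ and
$uf_{i}^{*}f_{j}u^{*}=e_{ij}$. Hence $u\cN u^{*}=M_{n}(N)$ for some
$N\subset\cM$. Since $\Phi^{*}(Y,Y')<\infty$, the algebras $\cN$ and $N$ are
factors. From $u\approx1$ we get
\begin{equation}
(Ex)_{ij}\approx E_{N}(x_{ij})\qquad\text{whenever }x\in M_{n}(\cM),\
\|x\|=O(1).\label{eq:entrywise}
\end{equation}

In particular, the entries of an element of $\cN$ of norm $O(1)$ are within
$O(1/\Lambda)$ of $N$. We apply this to the following elements:
\begin{align*}
p_{j}Yp_{j}&\approx e_{jj}\otimes(X_{j}+\sqrt{a}S_{j}),\\
p_{j}(Y'-j\Lambda^{2})p_{j}&\approx e_{jj}\otimes(X_{j}'+\sqrt{b}S_{j}'),\\
p_{i}Yp_{j}&\approx e_{ij}\otimes\sqrt{a}\,G_{ij}&&(i,j\geq2,\ i\neq j),\\
\Lambda^{-1}(y_{j}^{*}y_{j}-\Lambda^{2}p_{j})
&\approx e_{jj}\otimes\sqrt{a}\,(G_{1j}+G_{j1})&&(j\geq2).
\end{align*}
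The second relation holds because
\[
p_{j}(D-j)p_{j}=(p_{j}-e_{jj})(D-j)(p_{j}-e_{jj})=O(\Lambda^{-4}).
\]
The others follow from (\ref{eq:blocks}) and
$\|p_{j}-e_{jj}\|=O(\Lambda^{-2})$. The first two relations prove (i).

Let $\widetilde{Q}$ be generated by $Q$ and the off-diagonal entries of $G$ and
$G'$. Then $\cN\subset M_{n}(\widetilde{Q})$, and
$E_{\widetilde{Q}}X_{j}=E_{Q}X_{j}$ by (F1). So the $L^{2}$ distance from
$e_{jj}\otimes X_{j}$ to $\cN$ is at least $n^{-1/2}\|X_{j}-E_{Q}X_{j}\|_{2}$.
By (\ref{eq:entrywise}) this distance is
$n^{-1/2}\|X_{j}-E_{N}X_{j}\|_{2}+O(1/\Lambda)$, and (ii) follows.

Now apply Lemma \ref{lem:cond}, with variances $na$ and $nb$. It shows that
$J=E(G)/(n\sqrt{a})$ and $J'=E(G')/(n\sqrt{b})$ have norm $O(1)$, and that
$[J,Y]+[J',Y']=0$. Hence
\[
\Lambda[J,B]+\Lambda^{2}[J',D]=O(1).
\]
The off-diagonal entries of this relation give $J_{ij}'\approx0$ for $i\neq j$.
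Its $(j,j)$ entry gives $J_{j1}\approx J_{1j}$ for $j\geq2$. By
(\ref{eq:entrywise}),
\[
E_{N}G_{ij}'\approx0\quad(i\neq j),\qquad
E_{N}(G_{1j}-G_{j1})\approx0\quad(j\geq2).
\]

We can now list the entries of $Z-EZ=-\sqrt{a}(G-EG)$, up to errors
$O(1/\Lambda)$. The diagonal entries are $X_{j}-E_{N}X_{j}$. For $j\geq2$, the
$(1,j)$ entry is $-\frac{1}{2}\sqrt{a}(G_{1j}-G_{j1})$, of squared $L^{2}$ norm
$a/2$, and the $(j,1)$ entry is its adjoint. The remaining entries vanish.
Similarly, $Z'-EZ'$ has diagonal entries $X_{j}'-E_{N}X_{j}'$ and off-diagonal
entries $-\sqrt{b}\,G_{ij}'$. Therefore
\begin{align*}
n\|Z-EZ\|_{2}^{2}&=m(X|N)+(n-1)a+O(1/\Lambda),\\
n\|Z'-EZ'\|_{2}^{2}&=m(X'|N)+(n^{2}-n)b+O(1/\Lambda).
\end{align*}
Substituting into the norm formula of Lemma \ref{lem:cond} gives (iii).
\end{proof}

\begin{thm}\label{thm:pair}
There is a pair of self-adjoint variables whose free Fisher information along
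the semicircular flow is discontinuous at some $t>0$.
\end{thm}

\begin{proof}
Let $\rho=10^{-6}$, let $X$ be a $\rho$-expanding $n$-tuple, and let $X'=0$.
Put $a_{1}=512\rho$, and choose $0<a_{0}<a_{1}$ with $na_{0}\leq1/20$. We apply
Lemma \ref{lem:matrix} with $a=b\in[a_{0},a_{1}]$. Note that $(Y_{a},Y_{a}')$ is
the semicircular flow of $(Z,Z')$ at time $t=na$. By (iii), the function
\[
g(a)=(n^{2}+1)a-n^{3}a^{2}\Phi^{*}(Y_{a},Y_{a}')
\]
satisfies $g(a)=m(X|N_{a,a})+O(1/\Lambda)$.

Let $\Lambda$ be large. By (i), $m(X|N_{a,a})\leq na+O(1/\Lambda)$, and so
$g(a_{0})<1/2$. By (ii), (F1) and Lemma \ref{lem:large}, $g(a_{1})>1/2$. Finally,
(i) allows us to use Lemma \ref{lem:gap} with $t=a$ and
$\varepsilon=O(1/\Lambda)$. Together with Lemma \ref{lem:compare}, it shows that
$m(X|N_{a,a})\notin[1/10,9/10]$ for all $a\in[a_{0},a_{1}]$. Thus $g$ omits the
value $1/2$ on this interval, and cannot be continuous there.
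\end{proof}

For the change of variables formula, we let $X'$ carry enough information to
recover $X$. The increase in entropy then depends on which of the two tuples is
perturbed first.

\begin{thm}\label{thm:cov}
There are a self-adjoint pair $(U,V)$ with $\Phi^{*}(U,V)<\infty$ and a number
$\lambda>0$ such that
\[
\chi^{*}(U,\lambda V)\neq\chi^{*}(U,V)+\log\lambda.
\]
\end{thm}

\begin{proof}
Fix a $\frac{1}{2}$-expanding tuple $X'$, with $n'$ entries. Put
\[
b_{0}=\frac{1}{100n'},\qquad a_{0}=\frac{b_{0}}{20},\qquad
\rho=\frac{a_{0}}{1024},\qquad b_{1}=\frac{20a_{0}}{\rho},
\]
and let $X$ be $\rho$-expanding. Append zeros so that both tuples have the same
length $n$. We apply Lemma \ref{lem:matrix} on the rectangle
$[a_{0},20a_{0}]\times[b_{0},2b_{1}]$, and write $m=m(X|N_{a,b})$ and
$m'=m(X'|N_{a,b})$. Both numbers lie in $[0,1]$. We claim that for large
$\Lambda$,
\begin{equation}
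m\leq\tfrac{1}{10}\ \text{ if }b\leq2b_{0},\qquad
m\geq\tfrac{1}{2}\ \text{ if }a\geq2a_{0}\text{ and }b\geq b_{1}.
\label{eq:sides}
\end{equation}

In the first case, Lemma \ref{lem:compare} and (i) give
\[
m\leq2\delta(N_{a,b})\leq4m'\leq4n'b+O(1/\Lambda)\leq\tfrac{8}{100}+O(1/\Lambda).
\]
In the second case, put $\theta=a/(a+b)$ and $t=ab/(a+b)$. Then $\theta\leq\rho$
and $t\geq a/2\geq1024\rho$. The tuple
$X''=(\sqrt{1-\theta}\,X,\sqrt{\theta}\,X')$ is $2\rho$-expanding, because its
operator $T$ is the corresponding convex combination of those of $X$ and $X'$.
The algebra $Q$ in (ii) is generated by $X''+\sqrt{t}(S,S')$. By Lemma
\ref{lem:large},
\[
(1-\theta)m(X|Q)+\theta m(X'|Q)\geq1-4\rho.
\]
Hence $m(X|Q)\geq1-5\rho$, and (ii) completes the proof of (\ref{eq:sides}).

Suppose now that the theorem is false. The numbers
$F(a,b)=\chi^{*}(Y_{a},Y_{b}')$ are finite, since $\Phi^{*}(Y_{a},Y_{b}')<\infty$.
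It follows from (\ref{eq:chi}) that for any tuple $W$ of finite free Fisher
information,
\begin{equation}
\chi^{*}(W+\sqrt{r}S)-\chi^{*}(W)
=\frac{1}{2}\int_{0}^{r}\Phi^{*}(W+\sqrt{t}S)\,dt.\label{eq:debruijn}
\end{equation}
Given $x,y>0$, let $\lambda=\sqrt{x/y}$. For $s\geq0$, the pair
$(Y_{a+sx},\lambda Y_{b+sy}')$ has the law of the semicircular flow of
$(Y_{a},\lambda Y_{b}')$ at time $nsx$. Its free Fisher information is
$\|J\|_{2}^{2}+\lambda^{-2}\|J'\|_{2}^{2}$, where $J$ and $J'$ are taken at the
point $(a+sx,b+sy)$. By our supposition and (\ref{eq:debruijn}),
\[
F(a+x,b+y)-F(a,b)
=\frac{n}{2}\int_{0}^{1}\big(x\|J\|_{2}^{2}+y\|J'\|_{2}^{2}\big)\,ds.
\]
Thus the integral of $\|J\|_{2}^{2}\,da+\|J'\|_{2}^{2}\,db$, along a polygonal
path on which both coordinates strictly increase, depends only on the endpoints.
The same is then true of
\[
\omega=\left(\frac{n^{2}-n+1}{a}-n^{3}\|J\|_{2}^{2}\right)da
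+\left(\frac{n}{b}-n^{3}\|J'\|_{2}^{2}\right)db.
\]
By (iii), the coefficients of $\omega$ are $m/a^{2}+O(1/\Lambda)$ and
$m'/b^{2}+O(1/\Lambda)$.

Join $(a_{0},b_{0})$ to $(20a_{0},2b_{1})$ by two paths, each made of two
segments. The first passes through $(10a_{0},2b_{0})$. By (\ref{eq:sides}),
along this path
\[
\int\omega\leq\frac{1}{10}\int_{a_{0}}^{10a_{0}}\frac{da}{a^{2}}
+\int_{10a_{0}}^{20a_{0}}\frac{da}{a^{2}}+\frac{1}{b_{0}}+O(1/\Lambda)
\leq\frac{8}{40a_{0}}+O(1/\Lambda).
\]
The second passes through $(2a_{0},b_{1})$. Along it,
\[
\int\omega\geq\frac{1}{2}\int_{2a_{0}}^{20a_{0}}\frac{da}{a^{2}}-O(1/\Lambda)
=\frac{9}{40a_{0}}-O(1/\Lambda).
\]
For large $\Lambda$ this is a contradiction.
\end{proof}

\begin{cor}\label{cor:cov}
Let $A\in GL_{2}(\mathbb{R})$. The formula (\ref{eq:cov}) holds for all pairs of
finite free Fisher information if and only if $A$ is a multiple of an orthogonal
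matrix. In particular, there is such a pair with
$\chi^{*}(X_{1}+X_{2},X_{2})\neq\chi^{*}(X_{1},X_{2})$.
\end{cor}

\begin{proof}
Finiteness of $\Phi^{*}$ is preserved by $GL_{2}(\mathbb{R})$, since conjugate
variables transform by the inverse transpose. So the matrices for which
(\ref{eq:cov}) always holds form a group, and this group contains the non-zero
multiples of orthogonal matrices. Suppose it contains some other matrix. By the
singular value decomposition it then contains $d=\diag(1,c)$ for some $c>1$. As
a rotation $r$ moves from the identity to a quarter turn, the ratio of the
singular values of $drd$ passes continuously from $c^{2}$ to $1$. Hence the group
contains $\diag(1,\lambda)$ for all $\lambda\in[1,c^{2}]$, and so for all
$\lambda>0$. This contradicts Theorem \ref{thm:cov}.
\end{proof}

Both $\Phi^{*}$ and $\chi^{*}$ are additive over freely independent tuples
\cite{Voi98}. By adjoining free semicircular variables, we therefore obtain
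Theorems \ref{thm:pair} and \ref{thm:cov} for any number $n\geq2$ of variables.

\section{Remarks on the Classical and Microstates Cases.}

Let $X$ be a bounded classical random vector and let $G$ be an independent
standard Gaussian vector. The Fisher information of $X+\sqrt{t}G$ is related to
the estimation error exactly as in Lemma \ref{lem:cond}, but Bayes' formula
shows that this error is continuous in $t>0$. Our construction breaks down in
this setting already at (\ref{eq:moments}). Indeed, if $\sum X_{i}^{2}=1$ and
$\widetilde{X}$ is an independent copy of $X$, then
\[
\sum_{\bi}|\mathbb{E}(X_{i_{1}}\cdots X_{i_{r}})|^{2}
=\mathbb{E}\langle X,\widetilde{X}\rangle^{r}.
\]
The $r$-th root of the right-hand side tends to $1$ along even $r$, so no bound
with $\rho<1$ is possible.

The microstates entropy $\chi$ does satisfy (\ref{eq:cov}). The identity
$\chi(X+Y,Y)=\chi(X,Y)$, which enters the proof of the entropy power inequality
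in \cite{Shl07}, is thus unaffected by Corollary \ref{cor:cov}. It also follows
that $\chi$ and $\chi^{*}$ differ on at least one of the two pairs in Theorem
\ref{thm:cov}. As noted in the introduction, the fact that they can differ is
not new.

Our examples concern the flow at positive times. They do not decide whether the
non-microstates free entropy dimension, which depends only on the behavior as
$t\to0$, is invariant under linear changes of variables.

\end{document}
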